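\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}

\newcommand{\ch}{\mathrm{ch}}
\newcommand{\PP}{{\sf P}}
\newcommand{\EE}{{\sf E}}

\title{On the choice number of the binomial random graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We settle two problems on list colourings of sparse random structures.

First, we prove the conjecture of Alon, Krivelevich and Sudakov that the choice number of $G(n,p)$ is a.a.s.~asymptotic to its chromatic number whenever $np\to\infty$ and $p$ is bounded away from $1$. This was known for $p\geq n^{-1/3+o(1)}$. Our result holds for the on-line choice number and, when $p=o(1)$, shows that the ratio of the two parameters is $1+o(1/\ln(np))$. The asymptotic equality extends to random regular graphs.

Second, we prove the asymptotic equality for random $r$-uniform hypergraphs, removing the factor $r^{1/(r-1)}$ from a bound of Krivelevich and Vu.
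\end{abstract}

\section{Introduction}

Suppose that every vertex of a graph $G$ is given a list of $k$ colours. The {\it choice number} $\ch(G)$ is the least $k$ such that, whatever the lists are, $G$ has a proper colouring in which every vertex uses a colour from its own list. This parameter was introduced by Vizing~\cite{Vizing} and by Erd\H{o}s, Rubin and Taylor~\cite{ERT}. It is at least the chromatic number $\chi(G)$, and it is unbounded already on bipartite graphs. We compare the two parameters in the binomial random graph $G(n,p)$. Throughout the paper, $p=p(n)\leq p_0$ for some constant $p_0<1$, and
$$
\lambda=\ln\frac{1}{1-p}.
$$

The chromatic number is well understood. By the theorems of Bollob\'as~\cite{Bollobas} and {\L}uczak~\cite{Luczak}, if $np\to\infty$, then asymptotically almost surely (a.a.s.) $\chi(G(n,p))=(1+o(1))\frac{\lambda n}{2\ln(np)}$. Much sharper estimates are known for constant $np$~\cite{AN} and for constant $p$~\cite{Heckel,HP}.\\

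The choice number of $G(n,1/2)$ was asked about already in~\cite{ERT}. In 1992, Alon~\cite{Alon92} showed that it is $o(n)$, and soon afterwards Kahn (see~\cite{Alon93}) proved that it is asymptotic to the chromatic number. In 1999, Alon, Krivelevich and Sudakov~\cite{AKS} found the order of magnitude $np/\ln(np)$ for all $2<np\leq n/2$ (see also Vu~\cite{Vu}). They conjectured that {\it a.a.s.~$\ch(G(n,p))=(1+o(1))\chi(G(n,p))$ whenever $np\to\infty$}. Krivelevich~\cite{Krivelevich} confirmed this for $p\geq n^{-1/4+\varepsilon}$, and Krivelevich, Sudakov, Vu and Wormald~\cite{KSVW} for $p\geq n^{-1/3+\varepsilon}$. In the whole range, the best bound that we are aware of is $(2+o(1))\chi(G(n,p))$, due to Krivelevich and Vu~\cite{KV}.

The same question was studied for the {\it on-line choice number} $\chi_P(G)$ of Schauz~\cite{Schauz} and Zhu~\cite{Zhu}, which is defined by a game. In every round, Lister marks a non-empty set of uncoloured vertices, and Painter gives a new colour to an independent subset of it. Lister wins if some vertex remains uncoloured after being marked $k$ times, and $\chi_P(G)$ is the least $k$ for which Painter can prevent this. Lister may go through the colours of a list assignment one by one, and so $\ch(G)\leq\chi_P(G)$. In 2015, Frieze, Mitsche, P\'erez-Gim\'enez and Pra{\l}at~\cite{FMPP} proved that $\chi_P(G(n,p))$ is asymptotic to $\chi(G(n,p))$ when $p$ exceeds $n^{-1/3}$ by a polylogarithmic factor. For $np\geq(\ln n)^{2+\varepsilon}$, they obtained bounds that lose a factor between $2$ and $4$.

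We prove the conjecture in the on-line setting, with a more precise error term. Below, $G_{n,\Delta}$ is a uniformly random $\Delta$-regular graph on $n$ vertices, where $n\Delta$ is even.

\begin{theorem}\label{th:graphs}
Let $\varepsilon>0$ be a constant.
\begin{enumerate}
\item[(i)] Let $np\to\infty$, $d=\lambda n$ and $\ell=\ln d-\ln\ln d-\ln 2$. Then a.a.s.~$G=G(n,p)$ satisfies
$$
\frac{d}{2(\ell+\lambda+\varepsilon)}\leq\chi(G)\leq\ch(G)\leq\chi_P(G)\leq\frac{d}{2(\ell-3\lambda-\varepsilon)}.
$$
\item[(ii)] Let $\Delta\to\infty$ and $\Delta=o(n)$. Then a.a.s.~the upper bound in (i), with $p=\Delta/(n-1)$, holds for $\chi_P(G_{n,\Delta})$.
\end{enumerate}
\end{theorem}

{\it Remark.} By part (i), the ratio $\chi_P(G)/\chi(G)$ is always $1+O(1/\ln(np))$, and it is $1+o(1/\ln(np))$ when $p=o(1)$. In the range of part (ii), a.a.s.~$\chi(G_{n,\Delta})=(1+o(1))\frac{\Delta}{2\ln\Delta}$ by~\cite{CFRR,FL,KSVWreg}, so the three parameters are asymptotically equal for $G_{n,\Delta}$ too. We do not know whether a.a.s.~$\ch(G)=\chi(G)$ exactly.\\

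Let us turn to the binomial random $r$-uniform hypergraph $H_r(n,p)$. A colouring of a hypergraph is proper if no edge is monochromatic. In 2001, Krivelevich and Vu~\cite{KV} proved that the choice number of $H_r(n,p)$ is at most $r^{1/(r-1)}+o(1)$ times its chromatic number, and that this factor can be dropped for sufficiently dense hypergraphs. We show that it can be dropped as soon as the average degree tends to infinity.

\begin{theorem}\label{th:hyper}
Let $r\geq 2$ be a constant and $pn^{r-1}\to\infty$. Then a.a.s.~both $\chi(H_r(n,p))$ and $\ch(H_r(n,p))$ are equal to
$$
(1+o(1))\left(\frac{(r-1)\lambda n^{r-1}}{r!\,\ln(\lambda n^{r-1})}\right)^{1/(r-1)}.
$$
\end{theorem}

The asymptotics of the chromatic number here goes back to Krivelevich and Sudakov~\cite{KS} and the works cited there.\\

Our proofs resemble the scheme by which Balogh and Zhukovskii~\cite{BZ} found induced subgraphs of $G(n,p)$ with exactly a prescribed number of edges. They put a small supplementary part aside, do almost all of the work greedily, and spend the supplementary part on removing the remaining error. To make a step succeed whatever the previous steps have produced, they repeat a trial on many independent parts of the graph, so that its failure probability survives a union bound. Our supplementary part consists of colours, and our greedy step, as in the arguments of Bollob\'as and Kahn, removes a nearly maximum independent set.

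The repetition is the main difficulty. The lists are chosen after the graph, so the greedy step has to succeed in exponentially many vertex sets, and this is where the restriction $p\geq n^{-1/3+o(1)}$ came from. Our trials are many independent sets that share few pairs of vertices. We show that they can be chosen so that adding a sparse random graph is extremely unlikely to spoil all of them. A reverse hypercontractive inequality then gives the failure probability $\exp(-n(\lambda n)^{0.4})$, see Claim~\ref{cl:tail}. The idea of amplifying an exponentially weak second moment bound for independent sets is due to Frieze~\cite{Frieze}.

\section{Preliminaries}

\subsection{Notations}

The vertex set is $[n]=\{1,\ldots,n\}$, and $G(n,p)=H_2(n,p)$. We fix $r\geq 2$ and set
$$
d=\lambda^{1/(r-1)}n,\qquad L=\ln d,\qquad \alpha=\left(\frac{r!\,L}{\lambda}\right)^{1/(r-1)}=\frac{n}{d}\,(r!\,L)^{1/(r-1)}.
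$$
We always assume that $d\to\infty$. Since $p\leq\lambda=O(1)$, we also have $\alpha\to\infty$. A set of $j$ vertices is independent (i.e., contains no edge) with probability $e^{-\lambda\binom{j}{r}}$, and
\begin{equation}
\lambda\binom{j}{r}\leq\frac{\lambda j^r}{r!}=jL\left(\frac{j}{\alpha}\right)^{r-1}.
\label{eq:basic}
\end{equation}
Inequalities are claimed for $n$ large enough. All estimates are uniform over the sets and families under consideration.

\subsection{Probabilistic inequalities}

We use the following standard facts (see, e.g.,~\cite{AlonSpencer,JLR}). If $\xi$ is binomial and $\EE\xi\leq M/2$, then the Chernoff bounds give $\PP(\xi\geq M)\leq e^{-M/6}$ and $\PP(\xi\leq\EE\xi/2)\leq e^{-\EE\xi/8}$. For $Z\geq 0$, the Paley--Zygmund inequality gives $\PP(Z\geq\EE Z/2)\geq(\EE Z)^2/(4\EE Z^2)$. By the local lemma, if each of finitely many events has probability at most $q$ and is mutually independent of all but at most $M$ of the others, and $eq(M+1)\leq 1$, then with positive probability none of them occurs.

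The next claim is a weak form of reverse hypercontractivity (see Borell~\cite{Borell} and Mossel, Oleszkiewicz and Sen~\cite{MOS}). It is important that the exponent does not depend on the distribution of the coordinates. We include a short proof.

\begin{claim}\label{cl:noise}
Let $x$ be a random element of a finite product probability space, and let $0<\delta\leq 1$. Obtain $y$ from $x$ by resampling every coordinate independently with probability $\delta$. Then, for all events $\mathcal{A},\mathcal{B}$,
$$
\PP(x\in\mathcal{A},\,y\in\mathcal{B})\geq(\PP(\mathcal{A})\PP(\mathcal{B}))^s,\qquad s=\lceil 3/\delta^2\rceil.
$$
\end{claim}

{\it Proof.} Condition on the last coordinates of $x$ and $y$ and use induction on the number of coordinates. This reduces the claim to the inequality $\EE[f(x)^sg(y)^s]\geq(\EE f\,\EE g)^s$ for non-negative functions $f,g$ of a single coordinate. We may assume that $\EE f=\EE g=1$. Write $f=1+u$, $g=1+v$, and let $u_{\pm},v_{\pm}$ be the positive and negative parts.

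For $u\geq -1$, we have $(1+u)^s\geq(1+u)(1+(s-1)u)$. Together with the binomial theorem, this gives
$$
(1+u)^s\geq 1+su+\varphi(u),\qquad\varphi(u)=\binom{s}{2}u_+^2+(s-1)u_-^2.
$$
Also, $\EE(fg)^s\geq 1+s\EE(fg-1)=1+s\EE(uv)$. Hence
\begin{align*}
\EE[f(x)^sg(y)^s]&=(1-\delta)\EE(fg)^s+\delta\,\EE f^s\,\EE g^s\\
&\geq 1-s\EE(u_+v_-+u_-v_+)+\delta\,\EE(\varphi(u)+\varphi(v)).
\end{align*}
The last expression is at least $1$, because
$$
su_+v_-\leq\frac{s}{\delta}u_+^2+\frac{s\delta}{4}v_-^2\leq\delta\binom{s}{2}u_+^2+\delta(s-1)v_-^2,
$$
and the same holds with $u$ and $v$ exchanged. $\Box$

\subsection{Edges inside small sets}

\begin{claim}\label{cl:sparse}
Let $c>0$ be a constant and $D_c=6(d/L^c)^{r-1}$. A.a.s., every non-empty set $U$ of at most $n/L^c$ vertices spans fewer than $D_c|U|$ edges of $H_r(n,p)$.
\end{claim}

{\it Proof.} Let $1\leq u\leq n/L^c$, $z=uL^c/n$ and $m=\lceil D_cu\rceil$. We only use that any $m$ given edges are present with probability at most $(2p)^m$. Since $2ep\binom{u}{r}/m\leq ez^{r-1}/6\leq z/2$, the probability that some $u$-set spans at least $m$ edges is at most
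$$
\binom{n}{u}\left(\frac{z}{2}\right)^{m}\leq\left[\frac{eL^c}{z}\left(\frac{z}{2}\right)^{D_c}\right]^u\leq\left(eL^c2^{-D_c}\right)^u.
$$
The sum of these bounds over $u\geq 1$ tends to $0$. $\Box$

\subsection{Independent sets in spread families}

Both theorems rest on the following claim.

\begin{claim}\label{cl:tail}
Let $a$ be an integer with $n/(dL^5)\leq a\leq\alpha$, and let $\rho=L^{20}/d$. Let $\mathcal{F}$ be a non-empty family of $a$-subsets of $[n]$ such that
\begin{enumerate}
\item[(a)] every $J\subset[n]$ is contained in at most $\rho^{|J|}|\mathcal{F}|$ members of $\mathcal{F}$;
\item[(b)] if $(a/\alpha)^{r-1}>0.9$, then $|\mathcal{F}|e^{-\lambda\binom{a}{r}}\geq d^re^{a/L}$.
\end{enumerate}
Then, with probability at least $1-\exp(-nd^{0.4})$, some member of $\mathcal{F}$ can be made independent in $H_r(n,p)$ by deleting at most $rad^{-0.01}$ vertices.
\end{claim}

{\it Proof.} Let $H=H_r(n,p)$, and let $Z$ be the number of members of $\mathcal{F}$ that are independent in $H$. Set
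$$
j_0=ad^{-0.85},\quad t=\lceil ad^{-0.01}\rceil,\quad T=\left\lceil\frac{nd^{0.5}}{a}\right\rceil,\quad B=tT,\quad\delta=d^{-0.02}.
$$
Notice that $nd^{0.49}\leq B\leq 2nd^{0.5}$ and $T\leq 2d^{1.5}L^5$.\\

{\it Step 1: the second moment.} Let $\pi_j$ be the probability that two independently and uniformly chosen members of $\mathcal{F}$ have exactly $j$ common vertices, and let $\sigma_j=\pi_je^{\lambda\binom{j}{r}}$. Then $\EE Z^2=(\EE Z)^2\sum_j\sigma_j$. Call $j\leq a$ {\it large} if $j>j_0$ and $j\geq r$. Let us prove that
\begin{equation}
\sum_{j\text{ large}}(j/j_0)^r\sigma_j=o(e^{-j_0}).
\label{eq:overlap}
\end{equation}
Put $z_j=(j/\alpha)^{r-1}$. By (a), $\pi_j\leq\binom{a}{j}\rho^j$, and so~(\ref{eq:basic}) gives $\sigma_j\leq(ea\rho d^{z_j}/j)^j$. If $j$ is large and $z_j\leq 0.01$, then
$$
(j/j_0)^r\sigma_j\leq(j/j_0)^j\sigma_j\leq\left(eL^{20}d^{-0.14}\right)^j\leq d^{-0.05j}.
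$$
If $0.01<z_j\leq 0.9$, then $j\geq 0.01\alpha\to\infty$, and
$$
(j/j_0)^r\sigma_j\leq d^r\left(100eL^{20}d^{-0.1}\right)^j\leq d^{-0.05j}.
$$
These two ranges contribute at most $2d^{-0.05\max\{r,j_0\}}=o(e^{-j_0})$.

If there are $j$ with $z_j>0.9$, then the bound in (b) applies. For such $j$, write $i=a-j$. We have $\pi_j\leq\binom{a}{i}\binom{n}{i}/|\mathcal{F}|$ and
$$
\lambda\binom{a}{r}-\lambda\binom{j}{r}\geq i\lambda\binom{j}{r-1}=(1-o(1))\,irLz_j\geq 1.7\,iL.
$$
Since $n\leq adL^5$, it follows that
$$
\sum_{j:\,z_j>0.9}\sigma_j\leq\frac{1}{\EE Z}\sum_{i\geq 0}\frac{(and^{-1.7})^i}{(i!)^2}\leq\frac{\exp(2aL^{2.5}d^{-0.35})}{d^re^{a/L}}\leq d^{-r}e^{-j_0}.
$$
As $(j/j_0)^r\leq d^{0.85r}$, this proves~(\ref{eq:overlap}).

If $j$ is not large, then $\lambda\binom{j}{r}\leq j_0$ by~(\ref{eq:basic}). Therefore $\sum_j\sigma_j\leq 2e^{j_0}$, and $\PP(Z\geq\EE Z/2)\geq e^{-j_0}/8$. Let $Y$ be the sum of $\binom{|S\cap S'|}{r}$ over the ordered pairs of independent sets $S,S'\in\mathcal{F}$ for which $|S\cap S'|$ is large. By~(\ref{eq:overlap}) and Markov's inequality, $\PP(Y>j_0^r(\EE Z)^2/8)=o(e^{-j_0})$. So, with probability at least $e^{-j_0}/9$, we have $Z\geq\EE Z/2$ and $Y\leq j_0^rZ^2/2$. On this event, the average of $\binom{|S\cap S'|}{r}$ over all $Z^2$ pairs of independent members is at most $j_0^r$.

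Call a tuple $(S_1,\ldots,S_T)\in\mathcal{F}^T$ {\it scattered} if $\sum_{i<i'}\binom{|S_i\cap S_{i'}|}{r}\leq T^2j_0^r$, and {\it present} if all its sets are independent in $H$. On the above event, at least half of the $Z^T$ present tuples are scattered. Thus
\begin{equation}
\PP\left(\text{at least }\tfrac12(\EE Z/2)^T\text{ scattered tuples are present}\right)\geq e^{-j_0}/9.
\label{eq:many}
\end{equation}

{\it Step 2: almost all tuples withstand new edges.} Let $F$ be distributed as $H_r(n,\delta p)$. Say that $F$ {\it spoils} a set if the set contains $t$ disjoint edges of $F$. Let $M=\delta nd^{r-1}\geq nd^{0.98}$. The expected number of edges of $F$ is at most $M/2$, so $F$ has more than $M$ edges with probability at most $e^{-M/6}\leq e^{-10B}$. By (a), a fixed hypergraph with at most $M$ edges spoils a uniformly random member of $\mathcal{F}$ with probability at most
$$
\left(\frac{eM\rho^r}{t}\right)^t\leq\left(eL^{20r+5}d^{-0.01}\right)^t\leq e^{-10t}.
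$$
Hence $F$ spoils all the sets of a uniformly random tuple from $\mathcal{F}^T$ with probability at most $2e^{-10B}$.

Call a tuple {\it fragile} if $F$ spoils all its sets with probability greater than $e^{-5B}$. This is a deterministic property of the tuple. By Markov's inequality, at most $2e^{-5B}|\mathcal{F}|^T$ tuples are fragile.

The sets of a scattered tuple together contain at least $T\binom{a}{r}-T^2j_0^r$ distinct $r$-sets. By~(\ref{eq:basic}),
$$
\lambda T^2j_0^r\leq r!\,LT^2ad^{-1.7}\leq 2r!\,L^6d^{-0.2}\,aT=o(B).
$$
So the expected number of present tuples that are both scattered and fragile is at most $(\EE Z)^Te^{-5B+o(B)}$. Since $T\leq B$, their number reaches $\frac12(\EE Z/2)^T$ with probability at most $e^{-4B}$. Let $\mathcal{A}$ be the event that some non-fragile tuple is present. Comparing with~(\ref{eq:many}), we get
$$
\PP(\mathcal{A})\geq e^{-j_0}/9-e^{-4B}\geq e^{-n}.
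$$

{\it Step 3: resampling.} Let $\mathcal{B}$ be the event that every member of $\mathcal{F}$ contains $t$ disjoint edges. Obtain $H'$ from $H$ by resampling every $r$-set with probability $\delta$. The resampled $r$-sets that come out as edges form a hypergraph $F$ that is distributed as $H_r(n,\delta p)$ and is independent of $H$. Moreover, $H'\subset H\cup F$.

For every $H\in\mathcal{A}$, fix a non-fragile tuple present in $H$. If $H'\in\mathcal{B}$, then $F$ spoils all the sets of this tuple. Therefore $\PP(H\in\mathcal{A},\,H'\in\mathcal{B})\leq e^{-5B}$. Claim~\ref{cl:noise}, in which $s\leq 4d^{0.04}$, now gives
$$
\PP(\mathcal{B})\leq e^{n-5B/s}\leq\exp(-nd^{0.4}).
$$
Outside $\mathcal{B}$, some member of $\mathcal{F}$ contains at most $t-1$ disjoint edges. It becomes independent once the vertices of a maximal family of disjoint edges in it are deleted. $\Box$

\section{Proof of Theorem~\ref{th:graphs}}

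In this section $r=2$, so that $d=\lambda n$, $\alpha=2L/\lambda=2Ln/d$ and $\ell=\ln(n/\alpha)$.

The lower bound is the usual first moment estimate, which we recall in Section~\ref{sec:lower}. In Section~\ref{sec:upper}, we give a strategy for Painter. It relies on only two properties of the graph, and in Section~\ref{sec:regular} we check them for $G_{n,\Delta}$.

\subsection{Lower bound on $\chi$}\label{sec:lower}

Let $k=\left\lfloor\frac{d}{2(\ell+\lambda+\varepsilon)}\right\rfloor$. Then $\ln k\leq\ell+o(1)$. Every map $[n]\to[k]$ has at least $(n^2/k-n)/2$ monochromatic pairs. So the expected number of proper $k$-colourings is at most
$$
\exp\left[n\left(\ln k-\frac{d}{2k}+\frac{\lambda}{2}\right)\right]\leq e^{-(\varepsilon-o(1))n}\to 0.
$$

\subsection{Upper bound on $\chi_P$}\label{sec:upper}

We split the number of times that a vertex may be marked into a main part $\tau$ and a supplementary part $2D$. The main part suffices for all but $n/L^3$ vertices. The supplementary part pays for colouring the exceptional vertices and for their conflicts with the others.

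\subsubsection{The main and the supplementary parts}

Let $\eta=\varepsilon/2$, $\beta=L^{-5/4}$ and
$$
f(x)=\frac{2}{\lambda}\left(\ell+1+\ln x-\eta-3\lambda\right).
$$
This is slightly less than the typical independence number of a set of $xn$ vertices. For $L^{-3}/2\leq x\leq 1$, we have $\alpha/2\leq f(x)\leq\alpha-1$. Define
$$
x_0=1,\qquad x_{t+1}=x_t-(1-\beta)\frac{f(x_t)}{n},
$$
and stop at the first index $\tau$ with $x_{\tau}\leq L^{-3}$. Every step is at most $2L/d$, and so $x_{\tau}\geq L^{-3}/2$.

Since $f$ is increasing, $\int_{x_{t+1}}^{x_t}\frac{n}{f(x)}dx\geq 1-\beta$ for all $t<\tau$. Writing $\ell'=\ell-\eta-3\lambda$, we obtain
$$
(1-\beta)\tau\leq\frac{d}{2}\int_{x_{\tau}}^1\frac{dx}{\ell'+1+\ln x}=\frac{d}{2\ell'}\int_{x_{\tau}}^1\left(1-\frac{1+\ln x}{\ell'}+O\left(\frac{\ln^2L}{L^2}\right)\right)dx.
$$
Here $\int_{x_{\tau}}^1(1+\ln x)dx=-x_{\tau}\ln x_{\tau}>0$. Set $D=\lceil 12d/L^{5/2}\rceil$. Then
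\begin{equation}
\tau+2D\leq\frac{d}{2\ell'}\left(1+O(L^{-5/4})\right)\leq\frac{d}{2(\ell-3\lambda-\varepsilon)}.
\label{eq:budget}
\end{equation}
It remains to show that a.a.s.~$\chi_P(G)\leq\tau+2D$.

\subsubsection{The greedy step}

During the game, every vertex $v$ has an {\it age} $t(v)$, which is initially $0$. Old vertices have to be preferred to young ones. We arrange this with a potential function, in the manner of Erd\H{o}s and Selfridge~\cite{ES}.

Call a set $S$ together with ages $t:S\to\{0,\ldots,\tau-1\}$ {\it admissible} if $\sum_{v\in S}1/x_{t(v)}\leq n$. For $v\in S$, put
$$
f_v=f(x_{t(v)}),\qquad h_v=\frac{f_v}{nx_{t(v)}},\qquad w_v=\frac{1}{x_{t(v)+1}}.
$$
We call $w_v$ the {\it weight} of $v$. Notice that
\begin{equation}
\frac{L}{d}\leq h_v\leq\frac{2L^4}{d},\qquad 1\leq w_v\leq 2L^3,\qquad w_v-\frac{1}{x_{t(v)}}=(1-\beta)h_vw_v.
\label{eq:hw}
\end{equation}

\begin{claim}\label{cl:greedy}
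With probability at least $1-\exp(-nd^{1/3})$, for every admissible $(S,t)$ with $|S|>n/L^5$, there is a set $I\subset S$ that is independent in $G(n,p)$ and satisfies
\begin{equation}
\sum_{v\in I}w_v\geq(1-\beta)\sum_{v\in S}h_vw_v.
\label{eq:gain}
\end{equation}
\end{claim}

We postpone the proof to Section~\ref{sec:greedy_proof}. Let $G$ be any graph that has the property from Claim~\ref{cl:greedy}, and the property from Claim~\ref{cl:sparse} for $c=5$ and $c=5/2$.

An independent set satisfying~(\ref{eq:gain}) also exists when $|S|\leq n/L^5$. Indeed, every non-empty subset of $S$ then induces a graph with a vertex of degree less than $12d/L^5$. Hence $S$ splits into at most $13d/L^5$ independent sets. The heaviest of them carries at least a fraction $L^5/(13d)\geq\max_vh_v$ of the weight of $S$.

By~(\ref{eq:hw}) and~(\ref{eq:gain}), every admissible $(S,t)$ therefore has an independent subset $I$ such that
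\begin{equation}
\sum_{v\in S\setminus I}\frac{1}{x_{t(v)+1}}\leq\sum_{v\in S}\frac{1}{x_{t(v)}}.
\label{eq:potential}
\end{equation}

\subsubsection{Spending the supplementary part}

Painter maintains a growing ordered set $W$ of {\it exceptional} vertices, which is initially empty. A vertex stays in $W$ after it is coloured. When Lister marks a set $R$, Painter does the following.

\begin{enumerate}
\item She goes through $R\cap W$ in the order of $W$ and colours every vertex that has no neighbour already coloured in this round.
\item Let $S$ consist of the vertices of $R\setminus W$ that have no neighbour coloured in step 1. She colours an independent set $I\subset S$ satisfying~(\ref{eq:potential}) and increases by one the ages of the vertices of $S\setminus I$.
\item The vertices that have just reached the age $\tau$ join $W$; we call them {\it seeds}. Then, as long as some uncoloured vertex outside $W$ has at least $D$ neighbours in $W$, this vertex joins $W$ as well. The vertices that have joined in this round form a {\it batch}. It is placed at the end of $W$, and ordered so that each of its vertices has fewer than $D$ earlier neighbours in the batch.
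\end{enumerate}
Step 3 is an on-line version of the closure argument of {\L}uczak~\cite{LuczakNote}. Let us check that steps 2 and 3 can always be performed.

Let $\Phi$ be the sum of $1/x_{t(v)}$ over all seeds and all uncoloured vertices outside $W$. Initially $\Phi=n$. By~(\ref{eq:potential}), step 2 does not increase $\Phi$, and neither do the other steps. By induction, the set $S$ in step 2 is always admissible. Moreover, the number of seeds never exceeds $nx_{\tau}\leq n/L^3$.

Suppose that the number of non-seeds in $W$ catches up with the number $m\geq 1$ of seeds, and consider the first such moment. Then $|W|=2m\leq n/L^{5/2}$, while $W$ spans at least $Dm\geq D_{5/2}|W|$ edges. This contradicts Claim~\ref{cl:sparse}. So $|W|\leq 2n/L^3$ at all times. By Claim~\ref{cl:sparse} again, every non-empty subset of a batch induces a graph with a vertex of degree less than $D$, and the required order exists.\\

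Now fix a vertex $v$ and consider a round in which it is marked but not coloured. Either its age increases, which happens at most $\tau$ times, or it is blocked by a neighbour coloured in step 1. A neighbour can block $v$ only once, and blocking neighbours are of two kinds.

Those of the first kind belong to $W$ at the start of some round at which $v$ is uncoloured and outside $W$. By step 3, and since $W$ only grows, there are fewer than $D$ of them. Those of the second kind precede $v$ in its own batch, and there are fewer than $D$ of these too. Thus each half of the supplementary part covers one kind.

Hence no vertex remains uncoloured after $\tau+2D$ marks. Together with~(\ref{eq:budget}), this proves Theorem~\ref{th:graphs}.(i).

\subsubsection{Proof of Claim~\ref{cl:greedy}}\label{sec:greedy_proof}

There are at most $(\tau+1)^n\leq e^{nL}$ pairs $(S,t)$. So it is enough to show that a fixed admissible pair with $|S|>n/L^5$ fails with probability at most $\exp(-nd^{0.4})$. We construct a family $\mathcal{F}$, depending only on $(S,t)$, to which Claim~\ref{cl:tail} applies.

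Let $\Sigma=\sum_{v\in S}h_vw_v$. By~(\ref{eq:hw}), $\Sigma\geq n/(dL^4)$. Put $\xi=L^{-2/3}$ and split $S$ into $O(L^{2/3}\ln L)$ classes according to the value of $\lfloor\xi^{-1}\ln(1/x_{t(v)})\rfloor$. Discard the classes with fewer than $n/L^{15}$ vertices. They contain at most $n/L^{14}$ vertices in total and contribute $O(L^{-3})\Sigma$ to $\Sigma$. Let $S_1,\ldots,S_m$ be the remaining classes in the order of increasing age, and let $S^*$ be their union. Set
$$
\mu_i=\sum_{v\in S_i}h_v,\qquad\mu=\sum_{i=1}^m\mu_i,\qquad\bar w_i=\frac{1}{|S_i|}\sum_{v\in S_i}w_v.
$$
Inside a class, both $h_v$ and $w_v$ vary by a factor $1+O(\xi)$. So their covariance on the class is $O(\xi^2)$ times the product of their means, and
\begin{equation}
\sum_i\mu_i\bar w_i\geq\left(1-O(L^{-4/3})\right)\Sigma.
\label{eq:classes}
\end{equation}

We round the numbers $\mu_i$ by setting
$$
a_i=\Big\lceil\sum_{j\geq i}\mu_j\Big\rceil-\Big\lceil\sum_{j>i}\mu_j\Big\rceil,\qquad a=\sum_ia_i=\lceil\mu\rceil.
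$$
Then $a_i\geq 0$ and $|a_i-\mu_i|<1$. Since $\bar w_i$ increases with $i$, summation by parts gives $\Sigma':=\sum_ia_i\bar w_i\geq\sum_i\mu_i\bar w_i$. Admissibility means that
\begin{equation}
\sum_{v\in S}\frac{h_v}{f_v}\leq 1.
\label{eq:admissible}
\end{equation}
In particular, $\mu\leq\max_vf_v\leq\alpha-1$, and so $a\leq\alpha$. On the other hand, $a\geq|S^*|L/d\geq n/(dL^5)$.

Let $\mathcal{F}_0$ consist of the subsets of $S^*$ with exactly $a_i$ vertices in $S_i$ for every $i$. Their average weight is $\Sigma'$, and none has weight above $2\Sigma'$. Let $\mathcal{F}\subset\mathcal{F}_0$ consist of the sets of weight at least $(1-L^{-2})\Sigma'$. Then $|\mathcal{F}|\geq|\mathcal{F}_0|/(2L^2)$. The fraction of members of $\mathcal{F}$ that contain a given non-empty set $J$ is at most
$$
2L^2\left(\max_i\frac{a_i}{|S_i|}\right)^{|J|}\leq 2L^2\left(\frac{2L^{16}}{d}\right)^{|J|}\leq\rho^{|J|}.
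$$
This is condition (a).\\

Let us check (b). Assume that $a>0.9\alpha$. Then $a=\Omega(L)$, and so $m\ln(ea)=o(a)$ and $m\ln L=o(a)$. By Stirling's formula,
$$
\ln|\mathcal{F}|\geq\sum_{i:\,a_i>0}a_i\ln\frac{e|S_i|}{a_i}-o(a).
$$
If $\mu_i\geq 1$, then $a_i\ln(a_i/\mu_i)\leq 2$. If $\mu_i<1$, then $a_i\leq 1$ and $\mu_i\geq 1/(\lambda L^{14})$, so $a_i\ln(a_i/\mu_i)=O(\ln L)$. Furthermore, $\ln(e|S_i|/\mu_i)=L+O(\ln L)$ by~(\ref{eq:hw}), while $|a_i-\mu_i|<1$ and $a\geq\mu$. Therefore
$$
\ln|\mathcal{F}|\geq\sum_i\mu_i\ln\frac{e|S_i|}{\mu_i}-o(a)=\sum_{v\in S^*}h_v\ln\frac{e}{h_v}-o(a).
$$
Since $f_v\leq\alpha$ and $\ell=\ln(n/\alpha)$,
$$
\ln\frac{e}{h_v}\geq 1+\ln x_{t(v)}+\ell=\frac{\lambda f_v}{2}+\eta+3\lambda.
$$
By~(\ref{eq:admissible}) and the Cauchy--Schwarz inequality, $\sum_{v\in S^*}h_vf_v\geq\mu^2$. Also, $\binom{a}{2}\leq\mu(\mu+1)/2$. Hence
$$
\ln|\mathcal{F}|-\lambda\binom{a}{2}\geq\left(\eta+\frac{5\lambda}{2}\right)\mu-o(a)\geq\frac{\eta a}{2}+2\lambda a\geq\frac{a}{L}+2L,
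$$
where we used $\lambda a>1.8L$. This is condition (b).

By Claim~\ref{cl:tail}, with probability at least $1-\exp(-nd^{0.4})$, an independent set $I$ can be obtained from a member of $\mathcal{F}$ by deleting at most $2ad^{-0.01}$ vertices. Their total weight is at most $4aL^3d^{-0.01}\leq L^{-2}\Sigma'$, because $\Sigma'\geq a$. By~(\ref{eq:classes}), the weight of $I$ is at least $(1-O(L^{-4/3}))\Sigma\geq(1-\beta)\Sigma$. $\Box$

\subsection{Random regular graphs}\label{sec:regular}

Let $p=\Delta/(n-1)$, so that $d\sim\Delta$. It suffices to show that a.a.s.~$G_{n,\Delta}$ has the properties from Claims~\ref{cl:sparse} and~\ref{cl:greedy}.

By the enumeration formula of McKay and Wormald, established for all $1\leq\Delta\leq n-2$ by Liebenau and Wormald~\cite{LW}, the number of $\Delta$-regular graphs on $[n]$ is
$$
(1+o(1))\sqrt{2}\,e^{1/4}\left(p^p(1-p)^{1-p}\right)^{\binom{n}{2}}\binom{n-1}{\Delta}^n.
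$$
So $G(n,p)$ is $\Delta$-regular with probability $\Theta\left(\PP(\mathrm{Bin}(n-1,p)=\Delta)^n\right)=e^{-O(nL)}$. Conditioned on this event, it is distributed as $G_{n,\Delta}$. Hence the property from Claim~\ref{cl:greedy} fails in $G_{n,\Delta}$ with probability at most $\exp(O(nL)-nd^{1/3})\to 0$.

For Claim~\ref{cl:sparse}, we use the standard switching. Fix a set $E_0$ of $o(n\Delta)$ pairs and a pair $uv\notin E_0$. In a $\Delta$-regular graph containing $E_0\cup\{uv\}$, choose an oriented edge $xy\notin E_0$ such that $x$ is neither equal nor adjacent to $u$, and $y$ is neither equal nor adjacent to $v$. There are at least $n\Delta-2|E_0|-2\Delta(\Delta+1)=(1-o(1))n\Delta$ choices. Replacing $uv,xy$ with $ux,vy$ gives a $\Delta$-regular graph that contains $E_0$ but not $uv$, and each such graph arises in at most $\Delta^2$ ways. So, given that $E_0$ is present, $uv$ is an edge with probability at most $2p$.

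It follows that any $m=o(n\Delta)$ given edges are present with probability at most $(2p)^m$. This is all that the proof of Claim~\ref{cl:sparse} uses, and Theorem~\ref{th:graphs}.(ii) follows.

\section{Proof of Theorem~\ref{th:hyper}}

Let $H=H_r(n,p)$. The expression in the theorem is $(1+o(1))n/\alpha$. Fix a small constant $\eta>0$.

For $a=\lceil(1+\eta)\alpha\rceil$, we have $\ln\binom{n}{a}\leq a(L+1)$ and $\lambda\binom{a}{r}\geq(1+\eta-o(1))aL$. So a.a.s.~$H$ has no independent $a$-set, and $\chi(H)\geq\frac{n}{(1+\eta)\alpha}$.

Let $s=\lceil d/L^2\rceil=o(n/\alpha)$ be the size of the supplementary part. It remains to prove that a.a.s.~$H$ can be coloured from any lists of size $\left\lceil\frac{n}{(1-2\eta)\alpha}\right\rceil+s$.

\subsection{Removing the frequent colours}

Let $|U|\geq n/L^6$ and $a=\lfloor(1-\eta)\alpha\rfloor$, and let $\mathcal{F}$ consist of all $a$-subsets of $U$. Condition (a) of Claim~\ref{cl:tail} holds since $a/|U|\leq\rho$. Condition (b) holds since, by~(\ref{eq:basic}),
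$$
\ln|\mathcal{F}|-\lambda\binom{a}{r}\geq a\left(\ln\frac{|U|}{a}-(1-\eta)L\right)\geq\frac{\eta aL}{2}\geq rL+\frac{a}{L}.
$$
By the union bound over at most $2^n$ sets, a.a.s.~every such $U$ contains an independent set of size at least $(1-2\eta)\alpha$.

We now argue as Kahn did. While some colour belongs to the lists of at least $n/L^6$ uncoloured vertices, give it to an independent set of at least $(1-2\eta)\alpha$ of them and delete it from all lists. This happens at most $\frac{n}{(1-2\eta)\alpha}$ times. Let $U_0$ be the set of vertices left uncoloured, and shorten each of their lists to exactly $s$ colours. Every colour now belongs to fewer than $n/L^6$ of these lists. It suffices to colour the hypergraph induced on $U_0$.

\subsection{Spending the supplementary part}

Call two vertices {\it adjacent} if they lie in a common edge. The probability that some set of $u\leq 4nd^{-5r}$ vertices, $u\geq 1$, meets $2u$ edges in at least two vertices each is at most
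$$
\sum_u\binom{n}{u}\left(\frac{eu^2n^{r-2}p}{2u}\right)^{2u}\leq\sum_u\left(\frac{6ud^{2r-2}}{n}\right)^u=o(1).
$$
So we may assume that
\begin{equation}
\text{for }1\leq u\leq 4nd^{-5r},\text{ every $u$-set has fewer than }r^2u\text{ adjacent pairs.}
\label{eq:shadow}
\end{equation}
We also assume the property from Claim~\ref{cl:sparse} with $c=6$.

For $v\in U\subset U_0$, the {\it load} of $v$ in $U$ is the number of pairs consisting of an edge $E$ with $v\in E\subset U$ and a colour common to the lists of all vertices of $E$. For each colour, apply Claim~\ref{cl:sparse} to the set of vertices of $U$ whose lists contain it. This shows that the loads in $U$ sum to at most $rD_6s|U|$. Let $U_{i+1}$ consist of the vertices of $U_i$ whose load in $U_i$ exceeds $2rD_6s$. Then $|U_{i+1}|\leq|U_i|/2$, and so $|U_m|\leq nd^{-5r}$ for $m=\lceil 5r\log_2d\rceil$.

Give every colour an independent uniformly random label from $\{0,\ldots,m-1\}$. For $i<m$, call $v\in U_i\setminus U_{i+1}$ {\it poor} if its list has fewer than $s/(2m)$ colours with the label $i$. This has probability at most $e^{-s/(8m)}\leq d^{-5r}$, so we can fix a labelling with at most $nd^{-5r}$ poor vertices.

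Let $W_0$ consist of $U_m$ and the poor vertices. Starting from $W=W_0$, keep adding to $W$ vertices of $U_0$ that are adjacent to at least $2r^2$ vertices of $W$. By~(\ref{eq:shadow}), this process stops with $|W|\leq 2|W_0|\leq 4nd^{-5r}$. By~(\ref{eq:shadow}) again, $W$ can be ordered so that each vertex is adjacent to fewer than $2r^2$ earlier ones. Hence we can colour $W$ from its lists so that adjacent vertices get different colours.

For every vertex $v\in U_i\setminus U_{i+1}$ outside $W$, keep in its list only the colours that have the label $i$ and are not used on the vertices of $W$ adjacent to $v$. At least $s/(2m)-2r^2\geq s/(3m)$ colours remain. However the colouring is completed from these lists, no edge meeting $W$ is monochromatic.

Finally, let the vertices of $U_0\setminus W$ choose colours from their lists independently and uniformly. For an edge $E\subset U_0\setminus W$ and a colour common to its lists, consider the event that all vertices of $E$ choose this colour. It has probability at most $(3m/s)^r$. If the colour has the label $i$, then $E\subset U_i\setminus U_{i+1}$. So every vertex is involved in at most $2rD_6s$ such events. Since
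$$
e\left(2r^2D_6s+1\right)\left(\frac{3m}{s}\right)^r=O\left(L^{r-4(r-1)}\right)\to 0,
$$
the local lemma gives a choice with no monochromatic edge. As $\eta$ is arbitrary, Theorem~\ref{th:hyper} follows.

\end{document}
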